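# A short proof that free Burnside groups of large exponent are infinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Burnside group $B(m,n)$ is infinite for all $m\ge2$ and $n\ge2^{47}$. The proof treats odd and even exponents together. It assumes only textbook facts about hyperbolic groups, and no small cancellation theorem.

## 1. Introduction

Let $B(m,n)=F_m/F_m^n$, where $F_m$ is free of rank $m\ge2$.

**Previous results.** Novikov and Adian [NA] proved that $B(m,n)$ is infinite for large odd $n$, and Adian [Ad] obtained the bound $665$. Other proofs for odd exponents are due to Ol'shanskii [Ol], Delzant and Gromov [DG], Lysenok [L25], and Atkarskaya, Rips and Tent [ART]. The last gives the bound $557$, and improvements down to $413$ have been announced [JR, MMS, MM].

Ivanov [I92, I94] proved infiniteness for all $n\ge2^{48}$, and Lysenok [L96] for all $n\ge8000$. These proofs take about 300 and 200 pages. The simplest previous proof for even exponents that I know is Coulon's [Co]. It builds on geometric small cancellation theory and gives no explicit bound.

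**Results.** We give a short proof of Ivanov's theorem, with his range of exponents included.

**Theorem 1.** *If $m\ge2$ and $n\ge2^{47}$, then $B(m,n)$ is infinite.*

**Theorem 2.** *Let $m\ge2$, and let $n\ge10^{12}$ be odd or divisible by $256$.*

*(a) $B(m,n)$ is infinite.*

*(b) Its word and conjugacy problems are solvable.*

*(c) If $n$ is odd, its finite subgroups are cyclic. If $n=2^kn_0$ with $k>0$ and $n_0$ odd, each finite subgroup embeds in the direct product of a dihedral group of order $2n$ and several dihedral groups of order $2^{k+1}$.*

*(d) Its centre is trivial.*

Theorem 2(a) implies Theorem 1. Indeed, if $n\ge2^{47}$ and $256\nmid n$, then the odd part $n_0$ is at least $2^{40}>10^{12}$, and $B(m,n)$ maps onto $B(m,n_0)$.

The announcement [I92] states (b)–(d) without a divisibility condition, but the full paper [I94] assumes that $n$ is odd or divisible by $2^9$. Theorem 2 covers that range. I do not prove (b) or (d) for the remaining exponents. Some condition is necessary for (c): Section 10 shows that it fails when $n\equiv2\pmod4$ and $n>2$. The auxiliary Theorems B and C of [I92], which concern a particular presentation, are neither used nor reproved.

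**What is new, and what is borrowed.** As in [DG], we repeatedly cone off the axes of short elements and kill their $n$th powers. Our four induction hypotheses are versions of Coulon's invariants. The use of dihedral identities, half-turns and quarter-turns follows [Co], which builds on [I94, L96]. Lifting polygons by bending is due to Dahmani, Hagen and Sisto [DHS], who observed that it can replace the Cartan–Hadamard theorem; see also [CM].

The simplifications are these.

* Rescaling and coning off are a single operation on graphs, and it preserves the hyperbolicity constant exactly (Section 4).
* The Greendlinger-type lemma has a short proof by peak reduction (Lemma 8). This replaces van Kampen diagrams and the windmills of [DGO].
* Even torsion is controlled by one statement: any two lifts of a finite subgroup are conjugate (Lemma 14).

Sections 2–8 prove Theorem 2(a), and Section 9 proves (b)–(d).

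## 2. Hyperbolic graphs

Graphs are connected, points are vertices, and geodesics are shortest edge paths. Write $|x-y|$ for distance and
$$(x|y)_p=\tfrac12(|x-p|+|y-p|-|x-y|).$$
In this paper a graph is *hyperbolic* if
$$|x-z|+|y-w|\le\max\{|x-y|+|z-w|,\ |x-w|+|y-z|\}+4 \tag{1}$$
for all points. Equivalently, $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-2$.

**Lemma 3.** *The following hold in a hyperbolic graph.*

*(a) If $q\in[x,y]$, then $|p-q|\le\max\{|p-x|-|x-q|,\ |p-y|-|y-q|\}+4$. Also $\operatorname{dist}(p,[x,y])\le(x|y)_p+5$.*

*(b) Put $\mu(x,y)=2^{-(x|y)_p/4}$. Then $\mu(x_0,x_k)\le2\sum_{i=1}^k\mu(x_{i-1},x_i)$ for $k\ge1$.*

*(c) Let $\gamma,\gamma'$ be geodesics of length $l$ from $x$ to $y$ and from $x'$ to $y'$, with $|x-x'|,|y-y'|\le D$. Put $s=|x-y'|-l$. Then $|s|\le D$, and $|\gamma'(t)-\gamma(t+s)|\le12$ for $D\le t\le l-D$.*

*(d) If $g$ is an isometry of finite order, then $|p-g^2p|\le|p-gp|+4$.*

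*(e) A finite group of isometries moves some point by at most $9$.*

*(f) Given $x,y,z,w$, there is a point $p$ with $(x|y)_p,(z|w)_p\le5$ or with $(x|w)_p,(y|z)_p\le5$.*

*Proof.* (a) The first claim is (1). For the second, take $|x-q|=\lfloor(p|y)_x\rfloor$.

(b) This is Frink's argument [Fr]. By (1), for a chain of at most three steps, $\mu$ of the endpoints is at most twice the largest step. Let $\Sigma$ be the sum. Choose a step such that the steps before it, and those after it, each sum to at most $\Sigma/2$. By induction, $\mu$ of the endpoints of each of the at most three resulting pieces is at most $\Sigma$.

(c) By (1), $|y-x'|\le l-s+4$. Applying (a) to $\gamma'$ gives
$$|x-\gamma'(t)|\le t+s+4,\qquad |y-\gamma'(t)|\le l-t-s+8.$$
Now apply (a) to $\gamma$.

(d) Choose $j$ maximizing $|p-g^jp|$, and apply (1) to $p,g^{j-1}p,g^jp,g^{j+1}p$.

(e) Choose $x$ minimizing the maximal distance to a fixed orbit. If $|x-fx|\ge10$, then by (a) a middle vertex of $[x,fx]$ does better.

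(f) Take $p\in[x,y]$ with $|x-p|=\lfloor(y|z)_x\rfloor$. By (a), $(x|z)_p$ and $(y|z)_p$ are at most $3$. By (1), one of $(x|w)_p,(w|z)_p$ is at most $5$. ∎

Let $G$ act on a locally finite hyperbolic graph $X$, with finite vertex stabilizers and finitely many orbits. Then $G$ is a hyperbolic group. Put $\|g\|=\lim|x-g^ix|/i$, so that $\|g\|\le|x-gx|$ for every $x$. *Elementary* means finite or virtually infinite cyclic. We use the following standard facts [GH, BH].

* Every infinite elementary subgroup lies in a unique maximal one, which also contains its normalizer. For $g$ of infinite order, write $E(g)$ for the maximal one containing $g$.
* An infinite elementary group $E$ has a largest finite normal subgroup $C$, and $E/C$ is $\mathbb Z$ or $D_\infty$. Write $E^+$ for the preimage of the translation subgroup.
* Each $E=E(g)$ has an *axis*, meaning a bi-infinite geodesic at finite Hausdorff distance from an $E$-orbit. The group $E$ permutes its axes, and $E^+$ preserves their orientation.

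**Lemma 4.** *Any two axes of $E$ are at Hausdorff distance at most $12$. An element $g\in E^+$ moves every point of an axis by at most $\|g\|+24$.*

*Proof.* If axes $\ell,\ell'$ are oriented alike, then $|\ell(t)-\ell'(t)|$ is bounded. Apply Lemma 3(c) to longer and longer segments. Some value of $s$ recurs infinitely often, so $|\ell'(t)-\ell(t+s)|\le12$ for all $t$. For $\ell'=g\ell$, iteration gives $\|g\|\ge|s|-12$. ∎

## 3. The induction

Fix $n$ as in Theorem 2, and put
$$\rho=2\cdot10^5,\qquad \tau=9000,\qquad \Theta=25\rho,\qquad \varepsilon=1/4000.$$
Thus $n\varepsilon\ge50\Theta$. Let $P$ be cyclic of order $n$ if $n$ is odd, and dihedral of order $2n$ if $n$ is even. Let $P^+$ be its cyclic subgroup of order $n$.

Call a pair $(G,X)$ as above *good* if it has the following four properties.

* **(P1)** Every $g$ of infinite order has $\|g\|\ge\varepsilon$.
* **(P2)** Let $D\ge1$ be an integer and let $|x-y|\ge20D+\rho$. If every element of $S\subset G$ moves $x$ and $y$ by at most $D$, then $\langle S\rangle$ is elementary.
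* **(P3)** Every elementary subgroup has a homomorphism to some direct power $P^j$ with torsion-free kernel.
* **(P4)** Let $u_i=g^iug^{-i}$. If $\langle u_0,\dots,u_5\rangle$ is elementary, then so is $\langle u,g\rangle$.

By (P3), finite subgroups embed in some $P^j$, and an infinite elementary subgroup $E$ embeds in $(E/C)\times P^j$. Hence all squares and commutators in an elementary subgroup commute with one another.

Call a sequence $u_0,\dots,u_5$ as in (P4) a *chain*. Given (P3), the conclusion of (P4) is equivalent to
$$u_1u_2^{-1}=u_3u_4^{-1}. \tag{2}$$
Indeed, (2) says that the commutator $u_1u_2^{-1}$ commutes with $g^2$. Conversely, (2) implies that $g$ normalizes the elementary group $\langle u_1,u_2,u_3\rangle$.

The free group with its Cayley tree is good. Only (P2) needs comment. In a tree, Lemma 3(c) holds with $0$ in place of $12$. So the commutator of any two elements of $S$ fixes a middle vertex of $[x,y]$, and is trivial.

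Now let $(G,X)$ be good. Call an element *short* if it has infinite order and moves some point by at most $\tau$. Let $E_v$, $v\in V$, be the distinct groups $E(g)$ with $g$ short. The group $G$ acts on $V$ by conjugation, with finitely many orbits, and the stabilizer of $v$ is $E_v$.

Let $C_v$ be the largest finite normal subgroup of $E_v$, and let $g_v$ map to a generator $t$ of $E_v^+/C_v$. In the embedding $E_v\le(E_v/C_v)\times P^j$ we have $g_v^n=(t^n,1)$. If $E_v/C_v$ is dihedral, then $n$ is even by (P3). So $N_v=\langle g_v^n\rangle$ is exactly the set of $n$th powers in $E_v$, and
$$\bar E_v:=E_v/N_v\le P\times P^j, \tag{3}$$
where the first coordinate has kernel $C_v$. Let $K$ be the subgroup generated by all the $N_v$. It is normal; put $\bar G=G/K$.

**Proposition 5.** *There are a good pair $(\bar G,\bar X)$ and an equivariant map $x\mapsto\bar x$ from $X$ to $\bar X$, whose metric $\bar d$ satisfies $\bar d(\bar x,\bar y)\le\lceil|x-y|/2\rho\rceil$. Nontrivial elements of $K$ move every point of $X$ by more than $2\rho$.*

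*Proof of Theorem 2(a), assuming Proposition 5.* Start with $F_m$, its Cayley tree and the base vertex $o_0=1$. Iterating gives good pairs $(G_i,X_i)$ with base points $o_i$.

Any given $g\in F_m$ moves $o_i$ by at most $1$ for large $i$. In $G_i$ it then has finite order or is short. In either case $g^n=1$ in $G_{i+1}$. Since we impose only $n$th powers as relations, the direct limit of the $G_i$ is $B(m,n)$.

Suppose $B(m,n)$ is finite. Then $F_m^n$ is finitely generated, so some $G_i$ is finite. By (P3), two standard generators $a,b$ satisfy $[a^2,b^2]=1$ in $G_i$. But this word is nontrivial in $F_m$ and moves every base point by at most $8$. By Proposition 5, no step kills it. ∎

Sections 4–8 prove Proposition 5.

## 4. The cone-off

We assign a subset $Y_z\subset X$ to each $z\in X\sqcup V$. For $x\in X$, let $Y_x$ be the closed ball of radius $\rho$ about $x$. For $v\in V$, choose $Y_v$ equivariantly, within Hausdorff distance $50$ of an axis of $E_v$. For example, take the union of all its axes. Using (1) for balls and Lemma 3(a) for axes, we get
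$$\operatorname{dist}(p,Y_z)\le(a|b)_p+160\qquad(a,b\in Y_z,\ p\in X). \tag{4}$$

Let $\dot X$ be the graph on $X\sqcup V$ in which distinct vertices $z,z'$, not both in $V$, are adjacent when $Y_z\cap Y_{z'}\ne\emptyset$. Write $\dot d$ for its metric. Vertices in $V$ are *apices*, and the others are *ordinary*. Two distinct ordinary vertices are adjacent exactly when their distance in $X$ is at most $2\rho$. The notations $|x-y|$ and $(x|y)_p$ continue to refer to $X$.

**Lemma 6.** *Let $z_1,\dots,z_k$ be a path in $\dot X$ made of at most three geodesics. If $a\in Y_{z_1}$, $b\in Y_{z_k}$ and $(a|b)_p\le5$, then $\operatorname{dist}(p,Y_{z_i})\le200$ for some $i$. Consequently, $\dot X$ is hyperbolic.*

*Proof.* Put $d_i=\operatorname{dist}(p,Y_{z_i})$. Apply Lemma 3(b) to $x_0=a$, points $x_i\in Y_{z_i}\cap Y_{z_{i+1}}$, and $x_k=b$. With (4), this gives
$$2^{-5/4}\le2\sum_i2^{-(d_i-160)/4}.$$
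If $d_i\le j\rho$ for an integer $j\ge1$, then $\dot d(p,z_i)\le j$. There are at most $3(2j+1)\le9j$ such indices. So if every $d_i>200$, the sum is at most
$$9\cdot2^{-10}+\sum_{j\ge1}9(j+1)2^{40-j\rho/4}<1/100,$$
a contradiction.

Given four vertices $x,y,z,w$ of $\dot X$, choose a point in each of $Y_x,Y_y,Y_z,Y_w$ and apply Lemma 3(f). By the first claim, the resulting point $p$ is within $\dot d$-distance $1$ of two opposite sides of a geodesic quadrilateral $xyzw$. The sum of the four distances from $p$ to the corners is therefore at most the sum of those two sides plus $4$. This proves (1). ∎

For an apex $v$ and a vertex $x\ne v$, let $\pi_v(x)$ be the set of neighbours of $v$ on geodesics from $v$ to $x$. Define
$$\angle_v(x,y)=\max\{|a-b|:a\in\pi_v(x),\ b\in\pi_v(y)\}.$$
Angles are $G$-invariant and satisfy the triangle inequality. The *turn* of a path at an interior apex is the angle between the preceding and following vertices.

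**Lemma 7.** *If some geodesic from $x$ to $y$ misses $v$, then $\angle_v(x,y)\le\Theta$. In particular, $\pi_v(x)$ has diameter at most $\Theta$.*

*Proof.* First, for any vertex $z\ne v$, the set of points within $200$ of both $Y_v$ and $Y_z$ has diameter at most $2\rho+400$. This is clear if $z$ is ordinary. If $z$ is an apex, choose short elements in $E_v$ and $E_z$. They generate a non-elementary group, and by Lemma 4 they move these points by at most $\tau+524$. By (P2), the diameter is less than $20(\tau+524)+\rho<2\rho$.

Let $a\in\pi_v(x)$ and $b\in\pi_v(y)$. Follow geodesics from $a$ to $x$, from $x$ to $y$, and from $y$ to $b$, all missing $v$. This path has at most $2+5+2=9$ vertices within $\dot d$-distance $2$ of $v$.

Choose $a'\in Y_a\cap Y_v$ and $b'\in Y_b\cap Y_v$. By (4) and Lemma 6, each point of an $X$-geodesic $[a',b']$ is within $200$ of both $Y_v$ and some $Y_z$ with $z$ on the path. Such a $z$ has $\dot d(v,z)\le2$. Hence
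$$|a-b|\le2\rho+9(2\rho+401)<\Theta.\qquad∎$$

## 5. The quotient

By (P1), nontrivial elements of $N_v$ move every point of $X$ by at least $50\Theta$.

Fix $x\in X$. For $k,k'\in K$, write $k\to k'$, a *reduction at $w$*, if

* $k=sk'$ for some $s\in N_w\setminus\{1\}$, and
* there exist $a\in\pi_w(x)$ and $b\in\pi_w(k'x)$ with $|a-b|\le\Theta$.

In that case $sb\in\pi_w(kx)$, so $\angle_w(x,kx)\ge49\Theta$. Thus every geodesic from $x$ to $kx$ passes through $w$. Put $h(k)=\dot d(x,kx)$. Since $s$ fixes $w$,
$$h(k')\le\dot d(x,w)+\dot d(w,k'x)=h(k).$$

**Lemma 8.** *Every $k\in K$ admits a finite sequence of reductions $k\to\cdots\to1$.*

*Proof.* Let $R$ be the set of elements that do, including $1$. It suffices to show that $N_vk\subset R$ for all $k\in R$ and $v\in V$. We induct first on $h(k)$, and then on the length of a shortest sequence reducing $k$ to $1$.

Let $r\in N_v\setminus\{1\}$ and $y=kx$. If $\angle_v(x,y)\le\Theta$, then $rk\to k$ and we are done. This covers $k=1$.

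Otherwise, let $k=sk'\to k'$ be the first step of a shortest sequence, with $w,a,b$ as above. The induction hypothesis applies to $k'$. If $v=w$, then $rk=(rs)k'\in R$. If $v\ne w$, both apices lie on every geodesic from $x$ to $y$, and there are two possible orders.

*The order is $x,w,v,y$.* Put $k''=s^{-1}rk=(s^{-1}rs)k'$, which lies in $R$ by induction. Since $r$ fixes $v$,
$$\dot d(w,ry)\le\dot d(w,v)+\dot d(v,ry)=\dot d(w,y).$$
If the inequality is strict, then $h(k'')<h(k)$, so $rk=sk''\in R$ by induction. If equality holds, then $\pi_w(ry)\supset\pi_w(v)=\pi_w(y)$. Applying $s^{-1}$ gives $b\in\pi_w(k''x)$. Hence $rk\to k''$.

*The order is $x,v,w,y$.* Put $k''=rk'$, which lies in $R$ by induction. We have $rk=(rsr^{-1})k''$ and
$$\dot d(r^{-1}x,w)\le\dot d(r^{-1}x,v)+\dot d(v,w)=\dot d(x,w).$$
If the inequality is strict, then $h(k'')=\dot d(r^{-1}x,k'x)<h(k)$, so $rk\in R$ by induction. If equality holds, then $\pi_w(r^{-1}x)\supset\pi_w(v)=\pi_w(x)$. The points $ra,rb$ then show that $rk\to k''$ is a reduction at $rw$. ∎

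For $x,y\in X$, put $\alpha(x,y)=\sup_v\angle_v(x,y)$, or $0$ if $V$ is empty. This function is $G$-invariant and satisfies the triangle inequality. Lemma 8 gives
$$\alpha(x,kx)\ge49\Theta\qquad(x\in X,\ k\in K\setminus\{1\}). \tag{5}$$
In particular $|x-kx|>2\rho$, by Lemma 7.

A *lift* of a subgroup $H\le\bar G$ is a homomorphic section $H\to G$. From (5) we obtain:

**(L)** *Let $p\in X$. If every $f\in H$ has a preimage $\tilde f$ with $\alpha(p,\tilde fp)\le16\Theta$, then these preimages are unique and define a lift of $H$.*

Let $\bar X=\dot X/K$, with two orbits adjacent when they have adjacent representatives. Paths in $\bar X$ lift to $\dot X$, and lifts of geodesics are geodesics. The map $X\to\bar X$ satisfies the inequality in Proposition 5.

Suppose that $a$ and $ka$ are neighbours of an apex $v$, with $k\in K\setminus\{1\}$. Then $a,v,ka$ is a geodesic. So, with base point $a$, any reduction of $k$ is at $v$. Repeating this shows that $k\in N_v$.

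Consequently the stabilizer of $\bar v$ in $\bar G$ is the finite group $\bar E_v$, and the neighbours of $\bar v$ are the $N_v$-orbits of neighbours of $v$. Give these the metric $\min_{r\in N_v}|a-rb|$, and use it to define angles and turns in $\bar X$. All vertex stabilizers in $\bar G$ are finite and there are finitely many orbits of edges, so $\bar X$ is locally finite.

**Lemma 9.** *The graph $\bar X$ is hyperbolic, and Lemma 7 holds in $\bar X$.*

*Proof.* We show that any geodesic quadrilateral of positive length lifts to a closed one. Start at an ordinary vertex, so that there are at most five geodesic pieces. A lift runs from some $x$ to $kx$, with $k\in K$.

Suppose $k=sk'\to k'$ is a reduction at $w$. Since $49\Theta>5\Theta$, Lemma 7 shows that the lift passes through $w$. Apply $s^{-1}$ to the part after $w$. This gives another lift, ending at $k'x$. By Lemma 8 we eventually reach a closed lift.

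Projection preserves the lengths of the sides and does not increase diagonals or angles. So (1) descends to $\bar X$. Lemma 7 descends by lifting triangles with one vertex at the apex. ∎

**Lemma 10.** *Let a geodesic of length $l$ join ordinary vertices $\bar x,\bar y$ and have all turns at most $\theta$, where $\theta\ge\Theta$. Then all angles $\angle_v(\bar x,\bar y)$ are at most $\theta+2\Theta$. From any preimage $x$, the geodesic has a lift with the same turns. Its endpoint $y$ satisfies*
$$\alpha(x,y)\le\theta+2\Theta,\qquad |x-y|\le l\theta/2.$$

*Proof.* At each apex, choose the outgoing edge that realizes the turn. The angle bounds follow from Lemma 7. An edge between ordinary vertices covers $X$-distance at most $2\rho\le\theta/2$. Two edges through an apex cover at most $\theta$. ∎

Call a turn *sharp* if it exceeds $3\Theta$. At a sharp turn, the approximate translation in Lemma 3(c) becomes exact.

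**Lemma 11.** *Let $\gamma$ be a geodesic in $\bar X$ from $x$ to $y$, with a sharp turn at $v=\gamma(t)$. Let $W\subset\bar G$ be symmetric and contain $1$. Suppose that for each $g\in W$, some geodesics $[x,gx]$ and $[y,gy]$ miss $v$. Put $s(g)=\bar d(x,gy)-\bar d(x,y)$. Then for $g,h\in W$,*
$$gv=\gamma(t+s(g)),\qquad s(gh)=s(g)+s(h).$$

*Proof.* For all $g,h\in W$ we have $\angle_v(g^{-1}x,hy)>\Theta$. So $v$ lies on every geodesic from $g^{-1}x$ to $hy$. It follows that
$$\bar d(g^{-1}x,hy)+\bar d(x,y)=\bar d(g^{-1}x,y)+\bar d(x,hy),$$
which is the second formula. It also follows that $v\in g^{-1}\gamma$ and $\bar d(g^{-1}x,v)=t+s(g)$, which is the first. ∎

## 6. Finite subgroups

Write $\bar E_v$ and $C_v$ also for the groups attached to an apex $v$ of $\bar X$. An element of $\bar E_v\setminus C_v$ is a *rotation at $v$* if its first coordinate in (3) lies in $P^+$. Otherwise it is a *reflection at $v$*. Call a finite subgroup of $\bar G$ *pinned* if it contains a rotation at some apex, and *unpinned* otherwise.

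A rotation at $v$ has a power $f$ all of whose preimages in $E_v$ have the form $g_v^ic$, with $c\in C_v$ and $|i|\ge n/3$. These have stable length at least $n\varepsilon/3$. Hence
$$\angle_v(x,fx)>16\Theta\qquad\text{for all }x\ne v. \tag{6}$$
In particular, **a rotation at $v$ fixes no other vertex**.

A subgroup of $\bar E_v$ is therefore unpinned exactly when its first-coordinate image is trivial or generated by one reflection. We record a consequence.

**(R)** *If two unpinned subgroups of $\bar E_v$ generate a pinned subgroup, then their first-coordinate images are generated by distinct reflections. In particular, their intersection lies in $C_v$.*

**Lemma 12.** *Let $Z\subset\bar X$ be an orbit of a finite group $F\le\bar G$. If $\angle_v(z,z')>2\Theta$ for some $z,z'\in Z\setminus\{v\}$, then $\operatorname{diam}Fv<\operatorname{diam}Z$.*

*Proof.* For $p\ne v$, one of $\angle_v(p,z),\angle_v(p,z')$ exceeds $\Theta$. So for every vertex $p$,
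$$\bar d(p,v)<\max\{\bar d(p,z),\bar d(p,z')\}.$$
Taking $p\in Z$ shows that all distances between $Fv$ and $Z$ are less than $\operatorname{diam}Z$. Now take $p\in Fv$. ∎

**Lemma 13.** *A finite subgroup containing a rotation at $v$ lies in $\bar E_v$. Every unpinned finite subgroup has a lift. If it lies in $\bar E_v$, it has a lift into $E_v$.*

*Proof.* The preimage in $E_v$ of a finite subgroup of $E_v/C_v$ maps injectively to $\bar E_v$. Every unpinned subgroup of $\bar E_v$ lies in the image of such a group. This proves the last claim. It remains to show that a finite group $F$ fixing no apex is unpinned and has a lift.

Choose an $F$-orbit $Z$ of minimal diameter. By Lemma 12, all angles between points of $Z$ are at most $2\Theta$. Choose an ordinary vertex $\bar x$ on a geodesic between two, possibly equal, points of $Z$. This is possible because $Z$ is not a single apex.

For any apex $v$, one of the two subsegments from $\bar x$ to $Z$ misses $v$. The same holds for $f\bar x$, for each $f\in F$. Thus $\angle_v(\bar x,f\bar x)\le4\Theta$. By (6), $F$ is unpinned. By Lemma 10, each $f$ has a preimage with $\alpha(x,\tilde fx)\le6\Theta$. Apply (L). ∎

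**Lemma 14.** *Any two lifts $\sigma_1,\sigma_2$ of a finite subgroup $F\le\bar G$ are conjugate, as homomorphisms, by an element of $G$. If $F$ fixes no apex, they are conjugate by an element of $K$.*

*Proof.* First suppose that both lifts take values in one $E_v$. Write $\sigma_2(f)=r_f\sigma_1(f)$ with $r_f\in N_v$. If $f\in C_v$, then $r_f=1$, because $\sigma_2(f)$ has finite order. The subgroup $F\cap C_v$ has index at most $2$ in $F$.

If the index is $2$, then $n$ is even, and $r_f$ has a constant value $g_v^{ni}$ on the other coset. All $(n/2)$th powers in $P$ are central. So in $E_v\le D_\infty\times P^j$, conjugation by $g_v^{ni/2}$ fixes $C_v$ and multiplies each element outside $E_v^+$ on the left by $g_v^{ni}$. It takes $\sigma_1$ to $\sigma_2$.

For the general case, say that a lift $\sigma$ is *centred at* $p\in X$ if $\alpha(p,\sigma(f)p)\le\Theta$ for all $f$. By Lemma 3(e), choose $x_i\in X$ moved at most $9$ by $\sigma_i(F)$. Then $\sigma_i$ is centred at $x_i$, and $F$ moves $\bar x_i$ by at most $1$.

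Apply Lemma 11, with $W=F$, to a geodesic $\bar\gamma$ from $\bar x_1$ to $\bar x_2$. A homomorphism $F\to\mathbb Z$ is zero, so $F$ fixes every apex where $\bar\gamma$ turns sharply. Lift $\bar\gamma$ with the same turns to a path $\gamma$ from $x_1$ to $kx_2$, where $k\in K$. The lift $k\sigma_2k^{-1}$ is centred at its endpoint.

Let $a,v,b$ be a sharp turn of $\gamma$. For $f\in F$,
$$\angle_{\bar v}(\bar a,f\bar a)\le\angle_{\bar v}(\bar x_1,f\bar x_1)\le\Theta.$$
So $f$ has a preimage $\tilde f\in E_v$ with $|a-\tilde fa|\le\Theta$. Some geodesic from $a$ to $\tilde fa$ contains no apex other than $v$, so $\alpha(a,\tilde fa)\le\Theta$. By (L), there is a lift into $E_v$ centred at $a$. Likewise there is one centred at $b$. These two lifts are conjugate, by the first case.

Finally, remove the sharp apices from $\gamma$. The ends $p,q$ of each remaining piece satisfy $\alpha(p,q)\le5\Theta$. A lift $\sigma$ centred at $q$ therefore has $\alpha(p,\sigma(f)p)\le11\Theta$. By (L), it equals the lift centred at $p$.

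Following $\gamma$ proves the first claim. If $F$ fixes no apex, there are no sharp turns, and $\sigma_1=k\sigma_2k^{-1}$. ∎

Write $\sim$ for simultaneous conjugacy of tuples. Lemma 14 has the following immediate consequence.

**(C)** *Suppose $(f_i)\sim(f_i')$ in $\bar G$, and these tuples lie in finite subgroups with lifts $\sigma,\sigma'$. Then $(\sigma(f_i))\sim(\sigma'(f_i'))$ in $G$.*

## 7. Properties (P3) and (P4) for the quotient

When $n$ is even, a *half-turn at $v$* is a central involution of $\bar E_v$ that is a rotation at $v$. By (3), the image of $g_v^{n/2}$ is one.

**Proof of (P3).** A finite subgroup of $\bar G$ lifts to $G$ or lies in some $\bar E_v$. In either case it embeds in a power of $P$.

Let $H\le\bar G$ be infinite elementary, with largest finite normal subgroup $C$. The group $C$ is unpinned, since otherwise $H$ would fix its unique fixed vertex. We construct a homomorphism
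$$\phi:H\to G\quad\text{whose restriction to }C\text{ is a lift.} \tag{7}$$

If $H=C\rtimes\mathbb Z$, lift $C$ and use (C) to choose the image of the generator of $\mathbb Z$.

Otherwise $H=A*_CB$, where $C$ has index $2$ in both $A$ and $B$. We define a homomorphism $\lambda_A:A\to\bar G$ that fixes $C$ pointwise and has unpinned image. If $A$ is unpinned, take the inclusion.

If $A$ is pinned at $v$, its first-coordinate image contains that of $C$ with index $2$. Since $C$ is unpinned, the larger image is the product of the smaller one with the subgroup of order $2$ in $P^+$. Choose any half-turn $z$ at $v$, and put
$$\lambda_A(a)=\begin{cases}a,&a\in C,\\ az,&a\notin C.\end{cases}$$
Then $\lambda_A(A)$ has the same first-coordinate image as $C$, so it is unpinned.

Define $\lambda_B$ in the same way. Lift $\lambda_A(A)$ and $\lambda_B(B)$. By Lemma 14, we may conjugate one lift so that the two agree on $C$. This defines $\phi$.

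The group $\phi(H)$ is elementary. So (P3) for $G$ gives a homomorphism $H\to P^j$ that is injective on $C$. Add the natural map $H\to H/C\to P$ as another coordinate. (In the dihedral case $n$ is even, since $A$ embeds in a power of $P$.) The kernel is now torsion-free. ∎

The next lemma is the reason for assuming $256\mid n$.

**Lemma 15.** *Let $n$ be even, and let each of $w_1,\dots,w_5\in\bar E_v$ lie in $C_v$ or be a reflection. There are a half-turn $z$ and an element $q\in\bar E_v$ such that $qw_iq^{-1}=w_i$ when $w_i\in C_v$, and $qw_iq^{-1}=w_iz$ when $w_i$ is a reflection.*

*Proof.* Put $e_i=1$ in the first case and $e_i=-1$ in the second. In $\bar E_v$ define
$$q_0=g_v^{n/128},\qquad q_i=q_{i-1}\,w_iq_{i-1}^{e_i}w_i^{-1},\qquad q=q_5.$$
Since $q_0$ is a square, all its coordinates in (3) lie in $P^+$. In each coordinate, $w_i$ acts on $P^+$ by a sign. Step $i$ squares that coordinate if the sign is $e_i$, and makes it trivial otherwise.

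So $q$ agrees with $g_v^{n/4}$ in the coordinates where all five signs match, which include the first. It is trivial in the others. Thus $z=q^2$ is a half-turn, and $w_iqw_i^{-1}=q^{e_i}$ for each $i$. The claim follows. ∎

**Proof of (P4).** Let $u_i=g^iug^{-i}$ in $\bar G$, and suppose $H=\langle u_0,\dots,u_5\rangle$ is elementary. Put
$$H_0=\langle u_0,\dots,u_4\rangle,\qquad H_1=gH_0g^{-1}=\langle u_1,\dots,u_5\rangle.$$
If $H_0$ is infinite, then $g$ normalizes the maximal elementary subgroup containing $H$, and so belongs to it. Assume from now on that $H_0$ is finite.

*Case 1: $H$ is finite.* If $H_0$ is pinned at $v$, then $H$ contains rotations at both $v$ and $gv$. So $gv=v$, and $\langle u,g\rangle\le\bar E_v$.

Otherwise, $H_0$ and $H_1$ have lifts into a common elementary subgroup of $G$ that agree on $u_1,\dots,u_4$. If $H$ is unpinned, restrict a lift of $H$. If $H$ is pinned at $v$, lift both groups into $E_v$; the lifts agree because $u_1,\dots,u_4\in C_v$ by (R). By (C), the six lifted elements form a chain in $G$. They satisfy (2), and hence so do the $u_i$.

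*Case 2: $H$ is infinite.* Let $C$ be its largest finite normal subgroup. Since $H_0,H_1$ are finite and generate $H$, their images are distinct subgroups of order $2$ generating $H/C\cong D_\infty$. Therefore
$$H=A*_CB,\qquad A=CH_0,\qquad B=CH_1,$$
with $u_1,\dots,u_4\in C$ and $u_0,u_5\notin C$.

We shall choose the half-turns defining $\lambda_A,\lambda_B$ so that
$$(\lambda_A(u_0),u_1,u_2,u_3,u_4)\sim(u_1,u_2,u_3,u_4,\lambda_B(u_5)). \tag{8}$$
This suffices. By (C), the map $\phi$ in (7) then takes $u_0,\dots,u_5$ to a chain in the elementary group $\phi(H)$. That chain satisfies (2), and $\phi$ is injective on $C$.

Suppose first that $H_0,H_1$ are unpinned. If $B$ is pinned at $v$, apply (R) to $C$ and $H_1$. It shows that $u_1,\dots,u_4\in C_v$ and that $u_5$ is a reflection. Lemma 15 supplies a half-turn for which
$$(u_1,\dots,u_4,\lambda_B(u_5))\sim(u_1,\dots,u_5).$$
If $B$ is unpinned, this holds trivially. In the same way we arrange that the left side of (8) is conjugate to $(u_0,\dots,u_4)$. Conjugation by $g$ now gives (8).

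Suppose instead that $H_1$ is pinned at $v$. Then $B$ is pinned at $v$, and $A$ at $g^{-1}v$. The subgroup $\langle u_1,\dots,u_4\rangle\le C$ and its conjugate $\langle u_2,\dots,u_5\rangle$ are unpinned and generate $H_1$. By (R), $u_2,u_3,u_4\in C_v$, while $u_1,u_5$ are reflections.

Take $z,q$ from Lemma 15 for $u_1,\dots,u_5$. Use $z$ for $\lambda_B$ and $g^{-1}zg$ for $\lambda_A$. Conjugation by $g$ takes the left side of (8) to $(u_1z,u_2,u_3,u_4,u_5)$. Conjugation by $q$ takes this to $(u_1,u_2,u_3,u_4,u_5z)$, as required. ∎

## 8. Properties (P1) and (P2) for the quotient

Lemma 11 handles geodesics with a sharp turn. The next lemma handles the others.

**Lemma 16.** *Let a geodesic of length greater than $2D$ join ordinary vertices $\bar p,\bar q$ and have no sharp turn. Lift it with the same turns to a path from $p$ to $q$. If $\bar u\in\bar G$ moves $\bar p$ and $\bar q$ by at most $D$, then it has a preimage $u$ with*
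$$\alpha(p,up)\le13\Theta,\qquad |p-up|,\ |q-uq|\le6D\Theta.$$

*Proof.* An apex $w$ on $[\bar p,\bar u\bar p]$ cannot lie on $[\bar q,\bar u\bar q]$. Hence
$$\angle_w(\bar p,\bar u\bar p)\le\angle_w(\bar p,\bar q)+\angle_w(\bar q,\bar u\bar q)+\angle_w(\bar u\bar q,\bar u\bar p)\le(5+1+5)\Theta.$$
Lemma 10 gives a preimage $u$ with the required bounds at $p$. Symmetrically, there is a preimage $u'$ with the same bounds at $q$. Going through the points $up,p,q,u'q,u'p$ gives
$$\alpha(up,u'p)\le(13+5+13+5)\Theta.$$
By (5), $u=u'$. ∎

**Proof of (P1).** Let $\bar g$ have infinite order, and take an axis of $E(\bar g)$ in $\bar X$.

Suppose the axis has a sharp turn at $v$. Apply Lemma 11 with $W=\{\bar g^i:|i|\le N\}$ to a sufficiently long segment centred at $v$. It gives $\bar d(v,\bar g^Nv)=N\bar d(v,\bar gv)\ge N$. Thus $\|\bar g\|\ge1$.

Otherwise, fix an ordinary vertex $\bar p$ on the axis and a preimage $p$. By Lemmas 4 and 16, each $\bar g^i$ has a preimage $g_i$ with
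$$\alpha(p,g_ip)\le13\Theta,\qquad |p-g_ip|\le6\Theta(|i|\,\|\bar g\|+24).$$
By (L), $g_i=g_1^i$, so $\|g_1\|\le6\Theta\|\bar g\|$. The element $g_1$ is not short, because its image has infinite order. By Lemma 4, $\|g_1\|>\tau-24$. Hence
$$\|\bar g\|>(\tau-24)/(6\Theta)>\varepsilon.\qquad∎$$

**Proof of (P2).** Let $\gamma$ be a geodesic in $\bar X$ of length $l\ge20D+\rho$, whose endpoints are moved at most $D$ by every element of $S$. Choose a subsegment $\beta$ of $\gamma[9D,l-9D]$ with ordinary endpoints and length at least $\rho$. Define $s(g)$ as in Lemma 11.

Let $W$ be the set of elements represented by words of length at most $8$ in $S^{\pm1}$. Let $U\subset W$ consist of

* the elements of $S$ of finite order, and
* the values of those words that have exponent sum zero in every letter.

We claim that $\langle U\rangle$ is elementary.

Suppose $\beta$ has a sharp turn at $v$. Elements of $W$ move the endpoints of $\gamma$ by at most $8D$, so Lemma 11 applies. It shows that the words with zero exponent sums fix $v$. If $g\in S$ has finite order and $s(g)\ne0$, then $gv$ and $g^{-1}v$ lie on opposite sides of $v$ on $\gamma$. This contradicts Lemma 12 for $Z=\langle g\rangle v$. So $U$ fixes $v$, and $\langle U\rangle$ is finite.

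Suppose $\beta$ has no sharp turn. By Lemma 3(c), each $g\in S$ shifts $\gamma[D,l-D]$ by $s(g)$, with error at most $12$. The words with zero exponent sums therefore move points of $\beta$ by at most $96$. If $g\in S$ has finite order, Lemma 3(d) gives $2|s(g)|-24\le|s(g)|+16$. So $g$ moves these points by at most $52$.

Apply Lemma 16 to $\beta$, with displacement bound $100$. Elements of $U$ have preimages that move both ends $p,q$ of the lifted segment by at most $600\Theta$. Since $\dot d(p,q)\ge\rho$,
$$|p-q|>2\rho(\rho-1)>20\cdot600\Theta+\rho.$$
By (P2) for $G$, these preimages generate an elementary group. The claim follows.

If all elements of $S$ have finite order, we are done. Otherwise choose $g\in S$ of infinite order. For $h\in S$, put $u=ghg^{-1}h^{-1}$. The six elements $g^iug^{-i}$, $-3\le i\le2$, lie in $U$. By (P4), already proved for $\bar G$, we have $u\in E(g)$. Hence $hgh^{-1}\in E(g)$, so $h$ normalizes $E(g)$ and belongs to it. Thus $S\subset E(g)$. ∎

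This completes the proofs of Proposition 5, Theorem 2(a) and Theorem 1.

## 9. Proof of Theorem 2(b)–(d)

In this section $G\to\bar G$ denotes a step of the sequence $(G_i)$.

**Finite subgroups.** We show inductively that no nontrivial element of odd order commutes with an element of infinite order. Assume this for $G$. Each $C_v$ is then a $2$-group, since $g_v^n$ centralizes it. So every unpinned subgroup of $\bar E_v$ is a $2$-group.

Suppose $\bar u\ne1$ has odd order and commutes with $\bar h$ of infinite order. Then $\langle\bar u\rangle$ is unpinned, since $\bar h$ fixes no vertex. Hence it fixes no apex. Lift it to $\langle u\rangle$, and let $h$ be a preimage of $\bar h$. By Lemma 14, some element of $Kh$ commutes with $u$. That element has infinite order, a contradiction.

Let $Q$ be the quotient of $P$ by the odd part of $P^+$. Since $C_v$ is a $2$-group, (3) induces an embedding $\bar E_v\le P\times Q^j$.

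A finite subgroup of $B(m,n)$ is isomorphic to a subgroup of some $G_i$, because its multiplication table already holds at a finite stage. By repeated use of Lemma 13, it is trivial or embeds in a group $\bar E_v$ from some stage. This proves (c).

**The centre.** A central element of $B(m,n)$ comes from a central element of some $G_i$. So assume that $G$ has trivial centre, and let $c\in\bar G$ be central.

The element $c$ commutes with a rotation at each apex $v$, so it fixes $v$. It is not a reflection, because reflections are not central in $P$. It is not a rotation, because the infinite group $\bar G$ cannot fix $v$. Thus $c\in C_v$. By Lemma 4, it moves each neighbour of $v$ through an angle of at most $24+2(\rho+50)<\Theta$.

For the base point $o$, it follows that $\angle_v(\bar o,c\bar o)\le2\Theta$ at every apex. Lemma 10 gives a preimage $\tilde c$ with $\alpha(o,\tilde co)\le4\Theta$. For each standard generator $a$ we have $\alpha(o,ao)\le\Theta$, and so $\alpha(o,[\tilde c,a]o)\le10\Theta$. By (5), $[\tilde c,a]=1$. Hence $\tilde c=1$, which proves (d).

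**Decision problems.** Two words of length at most $2^i$ move $o_i$ by at most $1$, so they have finite order in $G_{i+1}$. Finite subgroups inject at every step, by Lemma 3(e) and Proposition 5. By (C), the two words are therefore conjugate in $B(m,n)$ if and only if they are conjugate in $G_{i+1}$.

The word and conjugacy problems in a hyperbolic group are solvable uniformly from a finite presentation [BH, Pa]. It remains to compute presentations of the $G_i$.

Describe $(G,X)$ by a finite presentation, representatives of the vertex orbits with their finite stabilizers, and representatives of the edge orbits. These data allow us to construct any ball in $X$. We compute the same data for $(\bar G,\bar X)$.

List the elements $g$ with $g^n\ne1$ that move a representative vertex $x$ by at most $\tau$. The groups $E(g)$ represent all orbits in $V$. Since $i\varepsilon\le|x-g^ix|\le i\tau$ for $i\ge0$, stability of quasigeodesics bounds the distance from each $g^ix$ to an axis $\ell$ by an absolute constant.

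Fix a sufficiently large absolute constant $N$, and let $I$ be a middle subsegment of $[x,g^Nx]$ of length $2\tau$. By Lemma 3(c), $I$ is within Hausdorff distance $12$ of an equally long segment of $\ell$. By Lemma 4, the $\langle g\rangle$-orbit of any point on any axis comes within $24$ of $I$. This has two consequences.

First, $E(g)I$ is within Hausdorff distance $24$ of $\ell$, so we may use it as $Y_v$. Second, every coset $\langle g\rangle h$ in $E(g)$ contains an element that moves a fixed point of $I$ by at most $3\tau$. We can list these elements, because $h\in E(g)$ exactly when $hg^nh^{-1}=g^{\pm n}$.

Together with $g$, the listed elements generate $E(g)$, and their $n$th powers generate the cyclic group $N_v$. A search finds a single generator of $N_v$. Two of the groups $E(g)$ are conjugate exactly when these generators are conjugate up to inversion, so we can discard repetitions. We now have a presentation of $\bar G$, the vertex stabilizers, and, from the segments $I$, the edge orbits of $\bar X$. This proves (b). ∎

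## 10. Part (c) needs a divisibility condition

**Proposition 17.** *Let $m\ge2$ and $n=2n_0$, with $n_0>1$ odd. Then some finite subgroup of $B(m,n)$ has a commutator of order $2$.*

For such $n$, the direct products in (c) have commutator subgroups of odd order. So (c) fails for these exponents.

*Proof.* Two involutions $u,w$ in $B(m,n)$ generate a finite group whose Sylow $2$-subgroups have exponent $2$. Hence some $c\in\langle u,w\rangle$ conjugates $w$ to an element commuting with $u$.

Apply this to $u=a^{n_0}$ and $w=bub^{-1}$, where $a,b$ are standard generators. In the quotient $(\mathbb Z/2)\wr(\mathbb Z/n_0)$ these are distinct commuting involutions, so $cwc^{-1}\ne u$. We obtain two distinct, commuting, conjugate involutions in $B(m,n)$.

Choose a longest sequence of independent commuting involutions $u_0,\dots,u_k$ for which some $g$ satisfies $gu_ig^{-1}=u_{i+1}$ for all $i<k$. We have $1\le k<n$, since $g^n=1$.

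Both $u_0$ and $w=gu_kg^{-1}$ centralize $u_1,\dots,u_k$. Choose $c\in\langle u_0,w\rangle$ as above, and put $h=cg$. Then $hu_ih^{-1}=u_{i+1}$ for $i<k$, and $hu_kh^{-1}$ commutes with all the $u_i$. By maximality, it lies in $\langle u_0,\dots,u_k\rangle$. So $\langle u_0,h\rangle$ is finite, and its commutator $[u_0,h]=u_0u_1$ has order $2$. ∎
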